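\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{Thm.A}{Theorem A}
\newtheorem*{Thm.B}{Theorem B}
\newtheorem*{Thm.C}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The Bogomolov--Miyaoka--Yau line]{Symplectic four-manifolds on
and below the Bogomolov--Miyaoka--Yau line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed aspherical symplectic $4$-manifolds with
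$c_1^2=3c_2>0$ that are not homotopy equivalent to complex surfaces,
infinitely many for each possible value of $c_2$. Thus Yau's
uniformization theorem has no symplectic analogue. The same
construction completes the realization of all Chern numbers with
$0\le c_1^2\le 3c_2$ and $c_1^2+c_2\in 12\ZZ$ by minimal symplectic
$4$-manifolds. The main tool is a symplectic surgery that trades
singular fibers of an elliptic fibration for cusps of an open
K\"ahler surface.
\end{abstract}

\maketitle

\tableofcontents

%===========================================================
\section*{Introduction}\noindent
A closed symplectic $4$-manifold $X$ has two Chern numbers, the Euler
characteristic $c_2$ and $c_1^2=2c_2+3\sigma$, where $\sigma$ is the
signature. The number $\chi_h=(c_1^2+c_2)/12$ is an integer. One calls
$X$ \emph{minimal} if it contains no symplectic sphere of square $-1$.
If $X$ is minimal and not ruled then $c_1^2\ge0$ by results of Taubes
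and Liu \cite{taubes2}, \cite{liu}. If moreover $X$ is K\"ahler, it
obeys the Bogomolov--Miyaoka--Yau inequality
\begin{equation}\label{BMY}
c_1^2\le 3c_2,\qquad\text{equivalently}\qquad c_1^2\le 9\chi_h,
\end{equation}
and a complex surface with $c_1^2=3c_2>0$ is either $\CC\PP^2$ or a
compact quotient of the unit ball \cite{miyaoka}, \cite{yau}. It is a
long-standing conjecture that (\ref{BMY}) does not need the K\"ahler
hypothesis, see \cite{gompfstipsicz}, \cite{feehanleness}. Two
questions go with this conjecture. Does equality force $X$ to be
K\"ahler? And are there any further constraints on the Chern numbers?

There are ranges in which symplectic objects turn out to be
holomorphic. Siebert and Tian proved this for genus-$2$ Lefschetz
fibrations with irreducible fibers and transitive monodromy, and for
symplectic surfaces of low degree in $\CC\PP^2$ \cite{sieberttian}.
In the other direction, the symplectic sum of Gompf and of McCarthy
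and Wolfson \cite{gompf}, \cite{mccarthywolfson} produces many
non-K\"ahler manifolds. All pairs with $0\le c_1^2<8\chi_h$ are now
realized by minimal, simply connected ones \cite{abbkp},
\cite{akhmedovpark}, and the ratio $c_1^2/\chi_h$ of simply connected
examples comes arbitrarily close to $9$ \cite{stipsicz},
\cite{roulleauurzua}. But a sum along surfaces of genus $g$ raises
$3c_2-c_1^2$ by $4(g-1)$, and ball quotients contain no symplectic
spheres or tori. To our knowledge the only symplectic manifolds found
so far with $c_1^2=3c_2>0$ are $\CC\PP^2$ and the ball quotients. The
latter exist for every $\chi_h\ge1$ \cite{cartwrightsteger}; for
Lefschetz fibrations on this line see \cite{bss}. Our main theorem
answers the first question in the negative.

\begin{Thm.A}
For every $n\ge1$ there are infinitely many homotopy types of closed
aspherical symplectic $4$-manifolds with
$$
c_1^2=3c_2=9n.
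$$
They can be chosen so that none is homotopy equivalent to a compact
complex surface, and none has the fundamental group of a compact
K\"ahler manifold.
\end{Thm.A}

The answer to the second question is also negative.

\begin{Thm.B}
For all integers $n\ge1$ and $0\le c\le 9n$ there is a minimal
symplectic $4$-manifold with $\chi_h=n$ and $c_1^2=c$. If $c\ge2$
there are infinitely many homotopy types of such manifolds that
contain no compact complex surface.
\end{Thm.B}

So if (\ref{BMY}) holds for minimal symplectic $4$-manifolds that are
not ruled, then Theorem~B and the $4$-torus give the complete list of
their Chern numbers. Minimality is the point here, since otherwise one
could just blow up ball quotients.

Both theorems come from one surgery. It removes elliptic curves of
\emph{negative} square from a K\"ahler surface and glues the
complement into an elliptic surface, in place of singular fibers.

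\begin{Thm.C}
Let $M$ be a compact K\"ahler surface, possibly disconnected, and let
$D=D_1\cup\ldots\cup D_k$ be a disjoint union of smooth elliptic
curves with $D_i^2=-e_i<0$ that meets every component of $M$. Suppose
there are a number $h>0$ and a holomorphic $2$-form $\Omega$ on
$M\setminus D$ with a simple pole along each $D_i$, such that the
imaginary parts of the periods of its residue on $D_i$ form the group
$h\ZZ$. Let $S$ be a relatively minimal K\"ahler elliptic surface with
distinct fibers $F_1,\ldots,F_k$ of Kodaira types
$\mathrm{I}_{e_1},\ldots,\mathrm{I}_{e_k}$.

Then the complements of suitable neighbourhoods of $D$ in $M$ and of
$\bigcup F_i$ in $S$ glue to a closed symplectic manifold $X$ with
$$
c_1^2(X)=(K_M+D)^2,\qquad c_2(X)=c_2(M)+c_2(S)-\textstyle\sum_i e_i.
$$
If $K_M+D$ is nef and $b^+(X)>1$ then $X$ is minimal.
\end{Thm.C}

The smallest case of Theorem~A is easy to describe. Hirzebruch found a
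non-compact ball quotient with Euler characteristic $1$ and four
cusps, each closed up by an elliptic curve of square $-1$
\cite{hirzebruch}. A general rational elliptic surface has twelve
nodal fibers. Replace these by three copies of Hirzebruch's manifold.
The result has the Euler characteristic and the signature of
$\CC\PP^2$.

The K\"ahler forms of the two sides cannot be matched, because the
tori that have to become fibers have area zero in $M$. We use
$\Re\Omega$ instead, and need the K\"ahler form of $M$ only to remove
the degeneracy along the zeros of $\Omega$.

Several ingredients have precedents. Capovilla closes up cusped ball
quotients by pieces built from torus bundles to obtain aspherical
smooth manifolds \cite{capovilla}. That the complement of an
anticanonical elliptic curve becomes the complement of a fiber of type
$\mathrm{I}_e$ under hyperk\"ahler rotation is a theorem of Collins,
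Jacob and Lin \cite{cjl}; Lemma~\ref{model} is an elementary local
relative of it for negative normal bundles. Adding the real part of a
holomorphic $2$-form to a K\"ahler form is a familiar device, and
Proposition~\ref{elliptic side} is Thurston's argument
\cite{thurston}.

\begin{remark}
We do not decide whether (\ref{BMY}) holds for symplectic manifolds.
Also, the manifolds that we construct have $b_1>0$. The existence of a
simply connected symplectic manifold with $c_1^2=3c_2$ other than
$\CC\PP^2$ is not settled here.
\end{remark}

\emph{Conventions:}\ \
Manifolds carry the orientation of their complex or symplectic
structure, and $K_X=-c_1(X)$. Homology classes in a closed manifold
are identified with their Poincar\'e duals. If $w$ is a local equation
of a smooth curve and $\Omega=\rho\wedge dw/w$ up to holomorphic
terms, the \emph{residue} of $\Omega$ is the restriction of $\rho$ to
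the curve. Two non-degenerate $2$-forms are \emph{homotopic} if they
are joined by a path of non-degenerate, not necessarily closed
$2$-forms. They then have the same orientation and the same canonical
class.

%===========================================================
\section{Torus bundles and singular fibers}\noindent
Both sides of the surgery will be brought into the following form. For
$e\ge1$ let $N_e$ be the quotient of $\RR\times(\RR/\ZZ)^2$ by
\begin{equation}\label{deck}
(\theta,u,v)\longmapsto(\theta+1,\,u,\,v-eu).
\end{equation}
This is a torus bundle over the circle. The tori $\Phi=\{\theta=0\}$
and $\Psi=\{u=0\}$ form a basis of $H_2(N_e,\RR)$. The group
$H_1(N_1,\ZZ)$ is freely generated by the \emph{$u$-circle}
$\{\theta=v=0\}$ and the \emph{$\theta$-circle} $\{u=v=0\}$, while the
\emph{$v$-circle} $\{\theta=u=0\}$ is null-homologous in $N_1$. For
$h>0$ we endow $\RR\times N_e$, with first coordinate $t$, with the
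symplectic form
$$
\omega_h=dt\wedge d\theta+h\,dv\wedge du .
$$
It is invariant under translation in $t$.

Let $p:S\to B$ be an elliptic fibration with a fiber of type
$\mathrm{I}_e$, that is, a cycle of $e$ rational curves, or a nodal
rational curve if $e=1$. We recall Kodaira's normal form
(\cite{bhpv}, V.9--10). There are a disk $\Delta\subset B$ with a
coordinate $q$ centered at the critical value, and a holomorphic map
$\CC^*\times\Delta\to S$ over $\Delta$, that identifies
$p^{-1}(\Delta\setminus\{0\})$ with the quotient of
$\CC^*\times(\Delta\setminus\{0\})$ by $(x,q)\mapsto(q^ex,q)$. We take
$|q|<1$ on $\Delta$.

\begin{lemma}\label{Tate}
The substitution
$$
q=\exp\big(2\pi(t+i\theta)\big),\qquad
x=\exp\big(2\pi(eu(t+i\theta)+iv)\big)
$$
identifies $p^{-1}(\Delta\setminus\{0\})$ with $(-\infty,t_*)\times
N_e$ for some $t_*\le0$. The forms $dt\wedge d\theta$ and $dv\wedge
du$ are positive on the base and on the fibers, respectively. The
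torus $\Psi$ is null-homologous in $p^{-1}(\Delta)$, and the
$v$-circle is a vanishing cycle.
\end{lemma}

\proof
Replacing $u$ by $u+1$ multiplies $x$ by $q^e$, and (\ref{deck}) fixes
both $q$ and $x$. On a fiber the complex orientation is given by
$$
d(eut)\wedge d(eu\theta+v)=-et\,dv\wedge du,
$$
and $t<0$. The torus $\Psi$ at level $t$ is $\{|x|=1,\ |q|=\exp(2\pi
t)\}$. It bounds the image of $\{|x|=1,\ |q|\le \exp(2\pi t)\}$.
Finally, the $v$-circle represents the invariant direction of the
monodromy, which is that of the vanishing cycles.
\qed
\medskip

Now let $S$ and $F_1,\ldots,F_k$ be as in Theorem~C. Choose disjoint
disks as above around the points $p(F_i)$, and a number $t_0$ with
$t_0+1<t_*$ for each of them. Let $W\subset S$ be the compact manifold
obtained by removing the fibers $F_i$ together with the sets
$\{t<t_0\}$.

\begin{proposition}\label{elliptic side}
For every $h>0$ there is a symplectic form on $W$ that is homotopic to
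a K\"ahler form of $S$ and that, after a rescaling of $t$ by a
positive constant, equals $\omega_h$ near each boundary component.
\end{proposition}

\proof
Take a K\"ahler form $\tau$ on $S$ for which the fibers have area $h$.
On each collar $[t_0,t_0+1]\times N_{e_i}$ the closed forms $\tau$ and
$\eta=h\,dv\wedge du$ have period $h$ on $\Phi$. By Lemma~\ref{Tate}
both have period $0$ on $\Psi$. Hence $\tau=\eta+d\lambda$ there. Let
$\chi(t)\in[0,1]$ vanish near $t_0$ and equal $1$ near $t_0+1$. Put
$\tau'=\eta+d(\chi\lambda)$ on the collars and $\tau'=\tau$ elsewhere.
On a fiber in a collar $\tau'$ restricts to $(1-\chi)\eta+\chi\tau$,
which is positive.

Let $\omega_B$ be an area form on $B$ that equals $dt\wedge d\theta$
below the collars. For $s\in[0,1]$ and $R>0$ consider
$$
\tau_s+R\,p^*\omega_B,\qquad \tau_s=(1-s)\tau'+s\tau .
$$
Outside the collars this form is K\"ahler. On the collars its square
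is $\tau_s^2+2R\,\tau_s\wedge p^*\omega_B$, which is positive for all
$s$ once $R$ is large. For $s=1$ we have a K\"ahler form of $S$. For
$s=0$ we have a symplectic form equal to $R\,dt\wedge d\theta+\eta$
near $\partial W$.
\qed

%===========================================================
\section{Logarithmic two-forms}\noindent
We now find the same collar at the ends of $M\setminus D$.

\begin{definition}
A \emph{logarithmic triple of height $h$} is a triple $(M,D,\Omega)$
with the properties listed in Theorem~C. Write $\rho_i$ for the
residue of $\Omega$ on $D_i$. A \emph{marking} is a choice of classes
$\alpha_i\in H_1(D_i,\ZZ)$ with $\Im\int_{\alpha_i}\rho_i=h$.
\end{definition}

The kernel of $\Im\int\rho_i:H_1(D_i,\ZZ)\to h\ZZ$ has a unique
generator $\beta_i$ with $\int_{\beta_i}\rho_i>0$. For any marking
$\alpha_i,\beta_i$ is a basis of $H_1(D_i,\ZZ)$. As a non-zero
holomorphic $1$-form on an elliptic curve, $\rho_i$ has no zeros. The
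zero divisor $C$ of $\Omega$ is therefore disjoint from $D$, and
$K_M+D$ is the class of $C$.

We first treat the linear case. Let $L$ be a holomorphic line bundle
of degree $-e<0$ on $\CC/(\ZZ\alpha+\ZZ\beta)$, where $\beta>0$ and
$\Im\alpha=h$. If $z$ is the coordinate on $\CC$ and $w$ is a linear
fiber coordinate in a local holomorphic trivialization, then
$$
\Omega_0=dz\wedge\frac{dw}{w}
$$
does not depend on the trivialization. It is a $2$-form on the
complement $L^\times$ of the zero section.

\begin{lemma}\label{model}
There is a symplectomorphism
$$
\big(L^\times,\tfrac1{2\pi}\Re\Omega_0\big)\simeq
(\RR\times N_e,\omega_h)
$$
under which $\exp(-2\pi t/\beta)$ is a hermitian norm on $L$. The
$u$-circle and the $\theta$-circle project to loops in the classes
$\alpha$ and $\beta$, and the $v$-circle is a meridian of the zero
section.
\end{lemma}

\proof
Consider the quotient of $\CC\times\CC$ by the two maps
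$$
(z,w)\longmapsto(z+\alpha,w),\qquad
(z,w)\longmapsto\big(z+\beta,\ \exp(-2\pi i e z/\alpha)\,w\big).
$$
The basis $(\beta,\alpha)$ is positively oriented. By the argument
principle a meromorphic section has degree $\frac1{2\pi i}
\int_0^\alpha(-2\pi ie/\alpha)\,dz=-e$. Since $e\ne0$, all line
bundles of degree $-e$ are translates of each other. So after a
translation of $z$ this quotient is $L$.

Write $\alpha=h(\mu+i)$ with $\mu\in\RR$ and introduce real
coordinates by
$$
z=s+u\alpha,\qquad w=\exp\big(2\pi(l+i\varphi)\big),\qquad
v=\varphi-\mu l .
$$
Then
$$
\tfrac1{2\pi}\Re\Omega_0=(ds+h\mu\,du)\wedge dl-h\,du\wedge d\varphi
=ds\wedge dl+h\,dv\wedge du .
$$
The first of the two maps is $u\mapsto u+1$. The second adds $\beta$
to $s$, fixes $u$, and adds to $l+i\varphi$ the number
$$
-ie\Big(u+\frac s\alpha\Big)=-ieu-\gamma s(1+i\mu),\qquad
\gamma=\frac{e}{h(1+\mu^2)} .
$$
It thus acts by
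$$
(s,l,u,v)\longmapsto(s+\beta,\ l-\gamma s,\ u,\ v-eu).
$$
Put $\theta=s/\beta$ and $t=-\beta l-\frac\gamma2\,s(s-\beta)$. Then
$t$ is invariant, the second map becomes (\ref{deck}), and $dt\wedge
d\theta=ds\wedge dl$. The function $\exp(-2\pi t/\beta)$ is $|w|$
times a positive function of $z$. The claims on the three circles can
be read off from the coordinates.
\qed
\medskip

Note that $t$ increases towards the zero section in Lemma~\ref{model},
and away from the singular fiber in Lemma~\ref{Tate}. So it is the
side of $M\setminus D$ that takes the place of the singular fiber.

\begin{proposition}\label{log side}
Let $(M,D,\Omega)$ be a marked logarithmic triple of height $h$. Then
$M\setminus D$ carries a symplectic form $\omega$ with the following
properties.
\begin{enumerate}
\item A punctured neighbourhood of $D_i$ is symplectomorphic to
$\big((T,\infty)\times N_{e_i},\omega_h\big)$ for $T\gg0$, with
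$t\to\infty$ towards $D_i$. The $u$-, $\theta$- and $v$-circles
correspond to $\alpha_i$, $\beta_i$ and a meridian of $D_i$.
\item $\omega$ tames the complex structure near $C$.
\item $\omega$ is homotopic to a K\"ahler form of $M$.
\end{enumerate}
\end{proposition}

\proof
By a theorem of Grauert (\cite{grauert}, \S4), a smooth elliptic curve
of negative square in a complex surface has a neighbourhood
biholomorphic to a neighbourhood of the zero section of its normal
bundle. Apply Lemma~\ref{model} to the normal bundle of $D_i$ with
$dz=\rho_i$ and the periods of $\alpha_i,\beta_i$. This provides a
form $\Omega_0$ and a norm $\|w\|$ near $D_i$. Let $U$ be a disjoint
union of small closed disk bundles around the $D_i$, disjoint from
$C$.

\emph{Linearizing $\Omega$.}\ On $U$ the form $\Omega-\Omega_0$ is
holomorphic, locally $g(z,w)\,dz\wedge dw$. The $1$-form
$$
\lambda=-\Re\Big(\Big(\int_0^w g(z,w')\,dw'\Big)dz\Big)
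$$
does not depend on the trivialization and satisfies
$d\lambda=\Re(\Omega-\Omega_0)$. Measure forms by their coefficients
in the frame $dz$, $dw/w$ and their conjugates, using finitely many
trivializations. Then $\Omega_0$ is constant, $\lambda$ and $d\lambda$
are $O(\|w\|)$, and $d\log\|w\|$ is bounded. Let
$\chi_\eps=\chi(\|w\|/\eps)$, where $\chi=0$ on $[0,\frac12]$ and
$\chi=1$ on $[1,\infty)$. The form $d\chi_\eps$ is bounded
independently of $\eps$. Put
$$
\omega'=\Re\Omega_0+d(\chi_\eps\lambda)\ \text{ on }U\setminus D,
\qquad \omega'=\Re\Omega\ \text{ elsewhere}.
$$
This form is closed. It agrees with $\Re\Omega$ for $\|w\|\ge\eps$,
and for $\|w\|\le\eps$ both differ from $\Re\Omega_0$ by $O(\eps)$.
Fix $\eps$ so small that all convex combinations of $\omega'$ and
$\Re\Omega$ are non-degenerate on $U\setminus D$.

\emph{Removing the degeneracy along $C$.}\ Let $\kappa$ be a K\"ahler
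form on $M$. Since $e_i\ne0$, the Gysin sequence shows that $\kappa$
is exact on $U\setminus D$. Cutting off a primitive, we get a closed
form $\kappa'$ on $M\setminus D$ that vanishes near $D$ and equals
$\kappa$ outside $U$. Consider
$$
\omega''=\omega'+\delta\kappa',\qquad \delta>0 .
$$
For reasons of type, $\Re\Omega\wedge\kappa=0$, and $\Re\Omega$
vanishes on complex lines. Outside $U$ the form
$\omega''=\Re\Omega+\delta\kappa$ hence tames the complex structure,
and in particular it is symplectic. On $U\setminus D$ it differs from
the non-degenerate form $\omega'$ only on a compact set. So $\omega''$
is symplectic for small $\delta$. Then $\omega=\omega''/2\pi$ has
properties (1) and~(2).

For (3) choose a function $\psi\ge0$ that vanishes near $D$ and equals
$1$ outside $U$. For small $\delta$ the segment from $\omega''$ to
$\Re\Omega+\delta\psi\kappa$ consists of non-degenerate forms. Indeed,
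it is constant outside $U$, and on $U\setminus D$ it is a small,
compactly supported perturbation of the segment from $\omega'$ to
$\Re\Omega$. Continue linearly to $\kappa$. The forms on this second
segment have square
$$
(1-s)^2(\Re\Omega)^2+\big((1-s)\delta\psi+s\big)^2\kappa^2,\qquad
s\in[0,1].
$$
This is positive, because $(\Re\Omega)^2>0$ away from $C$ and $\psi=1$
on $C$.
\qed

%===========================================================
\section{Trading fibers for cusps}\label{gluing}\noindent
Let $(M,D,\Omega)$ be a marked logarithmic triple of height $h$, and
let $S$ and $F_i$ be as in Theorem~C. Endow $W\subset S$ and
$M\setminus D$ with the symplectic forms of
Propositions~\ref{elliptic side} and \ref{log side}. Let $Z\subset
M\setminus D$ be the compact manifold obtained by cutting off each end
at a large value of $t$. Near the $i$-th boundary components of $Z$
and $W$ the symplectic form is $\omega_h$, with $t$ increasing out of
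$Z$ and into $W$. After a translation in $t$ the collars fit together,
and we obtain a closed connected symplectic manifold
$$
X=Z\cup W .
$$

\begin{proposition}\label{Chern numbers}
$c_2(X)=c_2(M)+c_2(S)-\sum e_i$ and $c_1^2(X)=(K_M+D)^2$.
\end{proposition}

\proof
The symplectic orientation agrees with the complex one on both $Z$ and
$W$. A neighbourhood of $D_i$ has Euler characteristic $0$ and
signature $-1$. A neighbourhood of $F_i$ has Euler characteristic
$e_i$ and signature $1-e_i$. This gives the formula for $c_2$, and by
Novikov additivity
$$
\sigma(X)=\big(\sigma(M)+k\big)+\big(\sigma(S)+\textstyle\sum(e_i-1)\big)
=\sigma(M)+\sigma(S)+\sum e_i .
$$
Hence $c_1^2(X)=K_M^2+K_S^2+\sum e_i$. Now $K_S^2=0$, and $K_M\cdot
D_i=e_i$ implies $(K_M+D)^2=K_M^2+\sum e_i$.
\qed

\begin{proposition}\label{minimal}
If $K_M+D$ is nef and $b^+(X)>1$ then $X$ is minimal.
\end{proposition}

\proof
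We use real coefficients. By the canonical bundle formula $K_S=\nu F$
for some number $\nu$, where $F$ is a smooth fiber in the interior of
$W$. By the homotopies in Propositions~\ref{elliptic side} and
\ref{log side}, the class $K_X$ restricts to $K_S|_W$ on $W$ and to
$K_M|_Z=C|_Z$ on $Z$. So $K_X-C-\nu F$ restricts to zero on both
pieces. By the Mayer--Vietoris sequence it is dual to a class in the
image of $H_2(\partial Z)$, which is spanned by the tori $\Phi$ and
$\Psi$ of the boundary components. Thus
\begin{equation}\label{canonical}
K_X-C\ \text{ is a linear combination of embedded tori of square }0 .
\end{equation}

Suppose $E$ is the class of a symplectic sphere of square $-1$, so
$K_X\cdot E=-1$. As $b^+>1$, the class $K_X$ is a Seiberg--Witten
basic class \cite{taubes1}. By the blow-up formula
\cite{fintushelstern} so is $K_X-2E$. By the adjunction inequality
\cite{kronheimermrowka} every basic class pairs trivially with every
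embedded torus of square zero. Hence so does $E$, and
(\ref{canonical}) gives $C\cdot E=-1$.

By Proposition~\ref{log side},2 there is a tamed almost complex
structure $J$ on $X$ that agrees with the complex structure of $M$
near $C$. For generic tamed almost complex structures $E$ is
represented by a pseudo-holomorphic sphere \cite{mcduff}. By Gromov
compactness $E=\sum m_aE_a$ with $m_a>0$ and with irreducible
$J$-holomorphic curves $E_a$. If $E_a$ is not a component of $C$ then
$C\cdot E_a\ge0$ by positivity of intersections. If it is a component,
the intersection number can be computed in $M$, where it equals
$(K_M+D)\cdot E_a\ge0$. Hence $C\cdot E\ge0$, a contradiction.
\qed

%===========================================================
\section{Two logarithmic triples}\label{triples}\noindent
Let $\xi=\exp(\pi i/3)$, so $\xi^2=\xi-1$. Put $\Lambda=\ZZ[\xi]$ and
$A=\CC^2/\Lambda^2$. Following Hirzebruch \cite{hirzebruch} consider
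the elliptic curves $T_i=\CC v_i/\Lambda v_i\subset A$ with
$$
v_1=(0,1),\quad v_2=(1,0),\quad v_3=(1,1),\quad v_4=(\xi,1).
$$
They are the zero loci of $z_1$, $z_2$, $z_1-z_2$ and $z_1-\xi z_2$
modulo $\Lambda$. All determinants $\det(v_i,v_j)$, $i\neq j$, are
units of $\Lambda$. So any two of the curves meet only at the origin,
and transversally. Let $\hat A$ be the blow-up of $A$ at the origin,
$G$ the exceptional curve and $D_i$ the strict transform of $T_i$. The
$D_i$ are disjoint and $D_i^2=-1$. For $d\in\{3,4\}$ put
$D^{(d)}=D_1\cup\ldots\cup D_d$.

Since $K_{\hat A}=G$, the class $K_{\hat A}+D^{(d)}$ is effective. It
has degree $d-1$ on $G$ and degree $0$ on $D_1,\ldots,D_d$. It is
therefore nef, and
\begin{equation}\label{numbers}
c_2(\hat A)=1,\qquad \big(K_{\hat A}+D^{(d)}\big)^2=d-1 .
\end{equation}
For $d=4$ this is the case of equality in the logarithmic version of
(\ref{BMY}). In fact, $\hat A\setminus D^{(4)}$ is a quotient of the
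unit ball in $\CC^2$ by a torsion-free lattice \cite{holzapfel}, see
also \cite{dicerbostover}. We use this only to prove asphericity.

Let $\zeta$ be the Weierstra\ss\ zeta function of $\Lambda$. Its poles
are simple, with residue $1$, and lie at the points of $\Lambda$. For
$\lambda\in\Lambda$ the difference $\zeta(z+\lambda)-\zeta(z)$ is
independent of $z$ and additive in $\lambda$. Hence
$$
f(z_1,z_2)=\zeta(z_1)-\zeta(z_2)-\zeta(z_1-z_2)
$$
is a meromorphic function on $A$. Define
$$
\Omega_3=f(z_1,z_2)\,dz_1\wedge dz_2,\qquad
\Omega_4=\big(f(z_1,z_2)+\xi^2f(z_1,\xi z_2)\big)\,dz_1\wedge dz_2 .
$$

\begin{lemma}\label{examples}
For $d\in\{3,4\}$ the triple $(\hat A,D^{(d)},\Omega_d)$ is
logarithmic of height $h=\sqrt3/2$. In $H_1(\hat A,\ZZ)=\Lambda^2$ we
have $\beta_1+\ldots+\beta_d=0$. For every $m\ge1$ there is a marking
with
$$
\Lambda^2/\langle\alpha_1,\ldots,\alpha_d\rangle\simeq
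\begin{cases}\ZZ\oplus\ZZ/m\ZZ,& d=3,\\ \ZZ/m\ZZ,& d=4.\end{cases}
$$
\end{lemma}

\proof
Near the origin $\Omega_d$ is the sum of a holomorphic form and of
constant multiples of forms $d\ell'\wedge d\ell/\ell$, with
$\ell,\ell'$ linear coordinates. In the chart $\ell'=x$, $\ell=xy$ of
the blow-up such a form equals $dx\wedge dy/y$. So $\Omega_d$ has no
pole along $G$, and at most simple poles along $D^{(d)}$.

Parametrize $D_i$ by $z\mapsto zv_i$. The residue is $r_i\,dz$, with
$r_i$ as in the tables below. For instance, along $z_1=0$ the polar
part of $\Omega_4$ is
$$
(1+\xi^2)\frac{dz_1}{z_1}\wedge dz_2=-\xi\,dz_2\wedge\frac{dz_1}{z_1},
$$
and along $z_2=0$ it is $-(1+\xi)\,dz_1\wedge dz_2/z_2$.
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccc}
d=3& D_1&D_2&D_3\\\hline
r_i&-1&-1&1\\
\beta_i&(0,-1)&(-1,0)&(1,1)\\
\alpha_i&(0,-\xi)&(-\xi,0)&(m+\xi,\,m+\xi)
\end{array}
$$
$$
\renewcommand{\arraystretch}{1.25}
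\begin{array}{c|cccc}
d=4& D_1&D_2&D_3&D_4\\\hline
r_i&-\xi&-1-\xi&1&\xi^2\\
\beta_i&(0,-\bar\xi)&(-1-\bar\xi,0)&(1,1)&(\bar\xi,\bar\xi^2)\\
\alpha_i&(0,(m-1)\xi-m)&(-1,0)&(1+\xi,\,1+\xi)&(\xi,1)
\end{array}
$$
The class $\lambda v_i$, $\lambda\in\Lambda$, has period
$r_i\lambda\in\Lambda$, and $\Im\Lambda=h\ZZ$. The periods of the
listed $\alpha_i$ are $\xi$, $\xi$, $m+\xi$ for $d=3$ and $m-1+\xi$,
$1+\xi$, $1+\xi$, $\xi^2$ for $d=4$. All have imaginary part $h$. So
the triples have height $h$ and the $\alpha_i$ are markings. Each
$\bar r_i$ is a primitive vector of the lattice $\Lambda$, hence
$\beta_i=\bar r_iv_i$ as listed. These add up to zero, because
$\bar\xi^2-\bar\xi+1=0$.

For $d=3$ the quotient by $\alpha_1,\alpha_2$ is $\ZZ^2$, and
$\alpha_3$ maps to $(m,m)$. For $d=4$ the inclusion of $0\times
\Lambda$ induces an isomorphism onto the quotient by
$\alpha_2,\alpha_4$. Since $\alpha_3=\alpha_4-\alpha_2+(0,\xi)$, the
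full quotient is $\Lambda/\langle\xi,(m-1)\xi-m\rangle=\ZZ/m\ZZ$.
\qed

%===========================================================
\section{Proofs of Theorems A, B and C}\noindent
\emph{Proof of Theorem~C.}\ Choose any marking and let $X$ be the
manifold of Section~\ref{gluing}. The assertions are
Propositions~\ref{Chern numbers} and \ref{minimal}.
\qed
\medskip

The other two theorems concern the following family. Fix integers
$n,m\ge1$ and $a,b\ge0$ with
$$
0<k:=3a+4b\le 12n .
$$
Let $S\to\CC\PP^1$ be a general Weierstra\ss\ fibration with
$\chi_h(S)=n$. It is projective and simply connected, has a section,
and its singular fibers are $12n$ nodal curves. Choose $k$ of them.
Let $(M,D,\Omega)$ be the disjoint union of $a$ copies of $(\hat
A,D^{(3)},\Omega_3)$ and $b$ copies of $(\hat A,D^{(4)},\Omega_4)$,
marked as in Lemma~\ref{examples}. Denote the glued manifold by
$X=X(n,a,b,m)$.

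\begin{lemma}\label{family}
The manifold $X=X(n,a,b,m)$ has the following properties.
\begin{enumerate}
\item $\chi_h(X)=n$ and $c_1^2(X)=2a+3b$.
\item $H_1(X,\ZZ)\simeq\ZZ^{3(a+b)}\oplus(\ZZ/m\ZZ)^{a+b}$.
\item $X$ is minimal.
\item $\pi_1(X)$ is not the fundamental group of a compact K\"ahler
manifold, and $X$ is not homotopy equivalent to a compact complex
surface.
\end{enumerate}
\end{lemma}

\proof
1)\ \ By Proposition~\ref{Chern numbers} and (\ref{numbers}) we have
$c_1^2=2a+3b$ and
$$
c_2=(a+b)+12n-(3a+4b)=12n-c_1^2 .
$$

\noindent
2)\ \ The first homology of a smooth fiber of $S$ is generated by
vanishing cycles, since $S$ is simply connected and has a section.
Every vanishing cycle is null-homologous in $W$. This is clear if its
nodal fiber lies in $W$. Otherwise it is the $v$-circle of a boundary
component, which is null-homologous in $N_1$. Hence $H_1(W)=
H_1(p(W))$. This group is generated by the $k$ $\theta$-circles, with
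the single relation that their sum vanishes.

The meridians of the $D_i$ are $v$-circles too, so
$H_1(Z)=H_1(M)=(\Lambda^2)^{a+b}$. On the $i$-th boundary component
the $u$-circle maps to $0$ in $H_1(W)$ and to $\alpha_i$ in $H_1(Z)$,
and the $\theta$-circle maps to $\beta_i$ in $H_1(Z)$.

Let $\Gamma$ be the graph with a vertex for $W$ and for each component
of $Z$, and with an edge for each boundary component. It is connected,
with $k$ edges and $a+b+1$ vertices, so $b_1(\Gamma)=2a+3b$. The
Mayer--Vietoris sequence now reads
$$
0\lra H_1(M)\big/\big\langle\alpha_1,\ldots,\alpha_k,\,
\textstyle\sum_i\beta_i\big\rangle\lra H_1(X)\lra H_1(\Gamma)\lra0 .
$$
By Lemma~\ref{examples} the term on the left is
$\ZZ^a\oplus(\ZZ/m\ZZ)^{a+b}$.
\smallskip

\noindent
3)\ \ We have $b^+=2\chi_h-1+b_1>1$, and $K_M+D$ is nef. Apply
Proposition~\ref{minimal}.
\smallskip

\noindent
4)\ \ The group $\pi_1(X)$ surjects onto the free group
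$\pi_1(\Gamma)$. Suppose that $Y$ is a compact K\"ahler manifold with
$\pi_1(Y)\simeq\pi_1(X)$. The induced map $Y\to\Gamma$ yields a
subspace of $H^1(Y,\RR)$ of dimension $2a+3b$ on which the cup product
vanishes. By the hard Lefschetz theorem such a subspace is isotropic
for a non-degenerate alternating form, so its dimension is at most
$b_1(Y)/2=\frac32(a+b)$. This is a contradiction.

Now let $Y$ be a compact complex surface homotopy equivalent to $X$,
and put $c=c_1^2(X)$. Then $0<c\le9n$. Depending on orientations,
$c_1^2(Y)$ equals $c$ or $4c_2(X)-c=48n-5c$. Both numbers are
positive. A compact complex surface with $c_1^2>0$ is projective
(\cite{bhpv}, IV.6), which we have just excluded.
\qed
\medskip

\noindent
\emph{Proof of Theorem~A.}\ Take $X=X(n,0,3n,m)$ for $m=1,2,\ldots$.
By Lemma~\ref{family} these manifolds have $c_1^2=9n$ and $c_2=3n$,
their first homology groups are pairwise non-isomorphic, and they have
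the asserted non-K\"ahler properties.

It remains to prove asphericity. All $12n$ singular fibers have been
removed, so $W$ is a torus bundle over a sphere with $12n$ holes. It
is aspherical, and the fundamental group of each boundary component
injects into $\pi_1(W)$. Each component of $Z$ is a compact core of
the ball quotient $\hat A\setminus D^{(4)}$. It is aspherical, and the
fundamental groups of its boundary components inject because they are
the cusp subgroups. A union of aspherical spaces along aspherical,
$\pi_1$-injective boundary components is aspherical.
\qed

\begin{remark}
The manifolds of Theorem~A carry no Einstein metric. By LeBrun's
theorem \cite{lebrun}, an Einstein metric on a symplectic $4$-manifold
with $b^+>1$ and $c_1^2=3c_2>0$ is complex hyperbolic. This is
impossible here, since the fundamental group contains $\ZZ^2$.
\end{remark}

\noindent
\emph{Proof of Theorem~B.}\ The cases $c=0$ and $c=1$ are known, see
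\cite{abbkp}, \cite{akhmedovpark}. Let $2\le c\le9n$. Choose
$a\in\{0,1,2\}$ with $2a\equiv c$ modulo $3$ and put $b=(c-2a)/3$.
Then $b\ge0$, because $c\neq1$. Moreover
$$
3a+4b=\frac{4c+a}3\le12n .
$$
This is clear for $a=0$, and for $a>0$ it follows from $c\le9n-1$. So
the manifolds $X(n,a,b,m)$, $m\ge1$, are defined. By
Lemma~\ref{family} they are minimal with $\chi_h=n$ and $c_1^2=c$, no
two of them are homotopy equivalent, and none is homotopy equivalent
to a compact complex surface.
\qed

%===========================================================
\end{document}
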